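# Streaming Entropy and All Symmetric Statistics via Subsampled Fingerprints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one streaming algorithm that is space-optimal, up to polylogarithmic factors, for every continuous symmetric statistic of a distribution and at every sample size. This covers Shannon and Rényi entropy, moments, support size and distance to uniformity. If some algorithm estimates such a statistic from $n$ independent samples using $P$ passes and $s$ bits, then ours does so from $(1+\varepsilon)n$ samples using one pass and $\tilde O(Ps)$ bits. The algorithm counts repetitions of randomly selected symbols in windows of many lengths. From these counts we generate a synthetic stream that no small-space algorithm can tell apart from samples of a slightly perturbed distribution. We also obtain a formula for the space complexity of every such testing problem, and show that memory can always be exchanged for samples at a linear rate.

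## 1 Introduction

The space needed to estimate the entropy of a data stream has been studied for two decades. For worst-case streams, Harvey, Nelson and Onak [16] gave near-optimal entropy sketches, and they ended by asking which other classes of functions can be handled. Zero-one laws now answer this for most sums over the frequencies [8, 9]. Much less is known when the stream consists of independent samples and the goal is to learn about their source.

**Motivation.** In this setting there are two resources, samples and memory. For example, the entropy of a distribution on $k$ symbols can be estimated to constant accuracy from $\Theta(k/\log k)$ samples if memory is free [21, 23], and from $O(k)$ samples with a few words of memory [1, 3]. Tradeoffs are also known for moments [7, 11, 19] and for uniformity testing [10, 12]. Each of these results has its own algorithm or its own lower bound argument. Acharya, Bhadane, Indyk and Sun [1] asked for such tradeoffs for testing and estimation problems in general. We determine them, up to polylogarithmic factors in space, for all problems that ignore the names of the symbols and tolerate small perturbations.

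**Our Techniques.** The *fingerprint* of a sample lists how many symbols occur once, twice, and so on. Our algorithm estimates fingerprints of windows of many lengths by subsampling the alphabet, in the manner of Indyk and Woodruff [17]. Guha, McGregor and Venkatasubramanian [14] showed that streaming algorithms can simulate procedures that sample symbols and probe their probabilities. Our task is a converse: we must show that no algorithm learns more than such a procedure does.

The main tool says that the expected output of a small-space algorithm is nearly a linear function of the frequency of almost every symbol. It has two uses. First, rare symbols can be exchanged for others whose fingerprint agrees up to subsampling noise. Second, frequent symbols missed by the subsampling can be inserted without being noticed. The proof combines the Hellinger method [4, 18] with a local form of an inequality of Hadar, Liu, Polyanskiy and Shayevitz [15]. The second use extends the needle lower bounds of [7, 19].

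**Universal Estimation.** Without a memory bound, P. Valiant [22] showed that one canonical tester handles all continuous symmetric properties, with a subpolynomial loss in samples. We borrow his separation of frequent from rare symbols. Profile maximum likelihood [2] is another universal method. Neither addresses space, and to our knowledge no earlier algorithm was known to be space-optimal for such a general class. Ours loses a factor $1+\varepsilon$ in samples and alphabet size, and a factor $\mathrm{poly}(\log(nk)/\varepsilon)$ in space (Theorem 3.1). Since it makes one pass, additional passes save no more than a proportional amount of space. We do not determine the optimal dependence on $\varepsilon$.

**Space Lower Bounds.** The same result expresses the space complexity of a testing problem in terms of expected fingerprints (Theorem 5.2). A multi-pass lower bound then requires only a calculation with Poisson probabilities, and this method always gives a nearly tight bound.

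**Trading Memory for Samples.** Raz [20] showed that restricting memory can increase sample complexity exponentially. For our problems the increase is at most quadratic. More precisely, $\tilde O(Q)$ times as many samples always reduce the space by a factor $Q$, up to polylogarithmic factors (Theorem 6.1).

## 2 Preliminaries

An algorithm reads $n$ independent samples from an unknown distribution $p$ on $[k]$. Its *space* is the number of bits it retains from one sample to the next. Its *cost* is its space times its number of passes. Computation between samples, and after the last one, is unrestricted. The algorithms we compete against get a clock and a random string for free, while ours pay for both. The *advantage* of an algorithm on two random inputs is the total variation distance between its outputs. To bound it, we may fix the random string.

Fix $0<\varepsilon\le1/10$, let $\delta$ be a sufficiently small constant multiple of $\varepsilon$, and put
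$$\ell=\log(nk/\delta),\qquad N=(1+\varepsilon/2)n .$$
Logarithms are natural, $C$ denotes a large absolute constant, and $\tilde O(f)$ means $f\cdot(\ell/\delta)^{O(1)}$. We assume $n\ge(\ell/\delta)^C$, as otherwise we can store the sample. We consider only costs $1\le s\le n\log_2(2k)$, since that many bits hold the whole input. We write $\mathrm{poi}_x(j)=\Pr[\mathrm{Poi}(x)=j]$.

For a vector or multiset $\lambda$ of nonnegative numbers, and $x>0$, define
$$R_\lambda(x)=\#\{i:\lambda_i\ge x\},\qquad W_\lambda(x)=\sum_i\min(\lambda_i,x)=\int_0^xR_\lambda .$$
We write $\mathrm{dist}(\lambda,\lambda')\le\gamma$ if, for all $x>0$,
$$R_\lambda(x)\le e^\gamma R_{\lambda'}(e^{-\gamma}x)\quad\text{and}\quad R_{\lambda'}(x)\le e^\gamma R_\lambda(e^{-\gamma}x).$$
This says that the log-log plots of size against rank are within $\gamma$ of each other. The distance ignores labels and satisfies the triangle inequality. It does not increase when the same multiset is added to both sides. If it is at most $\gamma$, then $W_\lambda$ and $W_{\lambda'}$ agree within a factor $e^{2\gamma}$, as do the sums of the entries.

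For nonnegative vectors, let $d(u,v)=\|\sqrt u-\sqrt v\|_2$. The following properties are standard.

**Fact 2.1.** The function $d^2$ is jointly convex and is at most $\|u-v\|_1$. For probability vectors it is at most the Kullback–Leibler divergence. A nonnegative matrix with column sums at most $a$ multiplies $d^2$ by at most $a$. For scalars, $d(u,v)^2\le\zeta$ implies $u\le e^\delta v+2\zeta/\delta$.

We work in continuous time. In a *product stream*, each symbol $i$ independently receives a random number $N_i$ of arrivals, at independent uniform times in $[0,1]$. If $N_i\sim\mathrm{Poi}(\lambda_i)$, this is the *Poisson stream with rates $\lambda$*. Its arrivals, in time order, are independent samples from $\lambda/\|\lambda\|_1$. All our streams have at most $2k$ symbols.

A *machine* is a deterministic algorithm that reads the arrivals in time order. Its update rule may depend on the pass, and it may apply any map to its state between passes. Its *record* is the list of its states at the ends of the passes. Its output $F\in[0,1]$ is a function of the record. Adding a counter turns an algorithm of cost $s$ into a machine of cost $O(s\ell)$ that truncates or pads the stream to length $n$.

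Cut $[0,1]$ into $J$ equal intervals. The *transcript* $\Pi_J$ lists the states at the ends of these intervals in all passes. For a machine of cost $s$, it has at most $sJ$ bits. It has the *rectangle property*: each event $\{\Pi_J=\pi\}$ is an intersection of $J$ events, each depending only on the arrivals in one interval.

## 3 Simulating Small-Space Algorithms

### 3.1 Overview

**Theorem 3.1.** There is a one-pass algorithm that reads at most $(1+\varepsilon)n$ samples and uses $\tilde O(s)$ bits, and from whose final state one can generate a random sequence $Y=(Y_1,\dots,Y_n)$ with the following property.

For every distribution $p$ on $[k]$ there is a random distribution $p'$ on $[\lfloor(1+\varepsilon)k\rfloor]$, always satisfying $\mathrm{dist}(p,p')\le\varepsilon$, such that no algorithm of cost $s$ distinguishes $Y$ from $n$ independent samples of $p'$ with advantage more than $\varepsilon$.

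Neither $Y$ nor $p'$ depends on the distinguishing algorithm. So we may run any algorithm of cost $s$ on $Y$ after the data have gone by.

Set $b=\lceil C\ell/\delta^2\rceil$ and $B=\lceil4b/\delta\rceil$. The *expected fingerprint* at window length $t$ is the vector $\Phi_t$ given by
$$\Phi_{t,j}=\sum_i\Pr[\min(\mathrm{Poi}(tp_i),2B)=j],\qquad1\le j\le2B.$$
Its sum $D_t=\sum_i(1-e^{-tp_i})$ is increasing and concave in $t$. Put $D=D_N$. Let $t_*=(1+\delta)N$ and $t_g=\delta Ne^{-\delta g}$, and let $L$ be the last index with $t_L\ge b$. We use the window lengths $\mathcal T=\{t_*,t_0,\dots,t_L\}$.

The algorithm has parameters $S=s(\ell/\delta)^C$ and $S_1=\tilde O(S)$, the latter given by Lemma 3.3.

> **Algorithm 1.** The universal summary.
>
> 1. Read $\mathrm{Poi}(\delta N)$ samples. Estimate their number of distinct symbols within a factor 2, with failure probability $\delta$, using $\tilde O(1)$ bits [5].
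> 2. If the estimate is at most $2S_1/\delta$, store the histogram of the next $n$ samples and stop.
> 3. Otherwise, in parallel for each $t\in\mathcal T$ and $q\in\{1,\frac12,\dots,2^{-\lceil\log_2k\rceil}\}$:
>    - Read $\lfloor t_*/t\rfloor$ windows of independent $\mathrm{Poi}(t)$ lengths.
>    - In each window, select each symbol with probability $q$, using a fresh $\lceil C\ell\rceil$-wise independent hash function. Count the selected symbols, capping counts at $2B$.
>    - Abandon $(t,q)$ if a window contains more than $S_1$ distinct selected symbols.
> 4. For each $t$, take the largest surviving $q$. Return $\hat\Phi_t$, the average fingerprint of the selected symbols divided by $q$.

**Definition 3.2.** A summary $(\hat\Phi_t)_{t\in\mathcal T}$ is *$S$-accurate* for $p$ if $D\ge S$ and
$$d(\hat\Phi_t,\Phi_t)^2\le\delta^2+\frac tN\cdot\frac{D_t}S\qquad\text{for all }t\in\mathcal T. \tag{3.1}$$

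**Lemma 3.3.** For every $S\ge1$ there is $S_1=\tilde O(S)$ such that, if $D\ge S_1$, Steps 3 and 4 return an $S$-accurate summary with probability $1-O(\delta)$.

The proofs of this lemma and the next are in Appendix A.1.

### 3.2 The Synthetic Stream

Let $\lambda=Np$, $R=R_\lambda$ and $W=W_\lambda$. For every integer $g$, put $x_g=(b/\delta)e^{\delta g}$. Then $t_g=bN/x_g$ and $R(x_{L+1})=0$.

**Heavy symbols.** For $0\le g\le L$, let $T_g=\sum_{j\ge b}\Phi_{t_g,j}$. By the choice of $b$ and a Chernoff bound,
$$R(x_{g+1})-\delta\le T_g\le R(x_{g-1})+\delta. \tag{3.2}$$
From the summary we compute $\hat T_g=\sum_{j\ge b}\hat\Phi_{t_g,j}$ and
$$\zeta_g=\frac{4t_g}{\delta NS}\max_{g'\ge g}\|\hat\Phi_{t_{g'}}\|_1,\qquad \hat R_g=\big\lceil e^{-\delta}\hat T_g-\zeta_g-3\delta\big\rceil_+,$$
$$H_g=\max_{g'\ge g}\big(\hat R_{g'}-\lfloor2\zeta_{g'}/\delta^2\rfloor\big)_+,\qquad H_{L+1}=0 .$$
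The synthetic stream has $H_g-H_{g+1}$ symbols with $\mathrm{Poi}(x_g)$ arrivals. We underestimate on purpose, so that the errors can later be repaired by insertions alone.

**Lemma 3.4.** Suppose the summary is $S$-accurate, and put $\eta=D/S$. There are integers $M_0\ge\dots\ge M_L\ge M_{L+1}=0$, with $M_g=\tilde O\big(W(x_g)/(Sx_g^2)\big)$, such that
$$(1-9\delta)R(x_{g+1})\le H_g+M_g\le R(x_{g-1}),$$
$$e^{-2\delta}T_0-\tilde O(\eta)\le H_0\le H_0+M_0\le T_0+1 .$$

**Light symbols.** For $1\le j\le B$, define
$$\hat\phi_j=\delta^2H_0\,\mathrm{poi}_1(j)+\sum_{h=0}^{b-1}\binom{j+h}h\frac{\delta^h}{(1+\delta)^{j+h}}\,\hat\Phi_{t_*,j+h}. \tag{3.3}$$
Let $\hat\psi=\mathsf A\hat\phi$, where
$$(\mathsf A\phi)_j=\phi_j+\delta\sum_{m=j}^B\frac{\phi_m}{m+1}.$$
The map $\mathsf A$ has column sums at most $1+\delta$, and it multiplies $\sum_jj\phi_j$ by $1+\delta/2$. Its purpose is to ensure that
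$$(\mathsf A\phi)_{j'}\ge\frac\delta{B+2}(\mathsf A\phi)_j\qquad\text{for }1\le j'\le j\le B. \tag{3.4}$$

We use $K=\lfloor(1+8\delta)k\rfloor-H_0$ further symbols. Each independently gets $j$ arrivals with probability $\hat\psi_j/K$, and otherwise gets none. This completes a product stream, and $Y$ is this stream truncated or padded to length $n$. If the probabilities are invalid, $Y$ is arbitrary.

### 3.3 Correctness

**Proposition 3.5.** Let $S\ge s(\ell/\delta)^C$, and fix a summary that is $S$-accurate for $p$. Then its synthetic stream satisfies the conclusion of Theorem 3.1, with distance and advantage $O(\delta)$.

**Proof.** We change the synthetic stream in three steps, using two lemmas from Section 4. The factors hidden by $\tilde O$ do not depend on $S$, so the choice of $S$ overcomes them.

*Step 1: giving rates to the light symbols.* Let $\chi(x)=\Pr[\mathrm{Poi}(\delta x)<b]$. Then $T_0=\sum_i(1-\chi(\lambda_i))$. Also $\chi\ge1-\delta/k$ on $[0,x_{-1}]$, and $\chi\le\delta/k$ on $[x_1,\infty)$.

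Since $\eta\ge1$, we can fix an integer $r=\tilde O(\eta)$ with $r\ge b$ such that $H_0$ and $H_0+M_0$ are within $2\delta T_0+\delta r$ of $T_0$. By the choice of $S$, we have $r\le\delta^2D/32$.

Place mass $\chi(\lambda_i)$ at each positive $\lambda_i$, and delete the $(r-T_0)_+$ units of mass at the largest rates. Call the resulting measure $\nu$. Add an atom of mass $\delta^2H_0$ at rate 1 to obtain $\nu^+$, and put
$$\phi_j=\int\mathrm{poi}_x(j)\,d\nu^+(x),\qquad1\le j\le B.$$

With $\Phi$ in place of $\hat\Phi$, the sum in (3.3) equals $\sum_i\chi(\lambda_i)\mathrm{poi}_{\lambda_i}(j)$. The matrix in that sum has column sums at most 1. Hence (3.1) and Fact 2.1 give $d(\phi,\hat\phi)^2=O(\eta+r)=\tilde O(\eta)$.

By the choice of $B$, we have $\int\Pr[\mathrm{Poi}(x)>B]\,d\nu^+(x)=O(\delta)$. Therefore
$$\|\phi\|_1\ge(D-T_0)_+-r-O(\delta)+\tfrac12\delta^2H_0\ge\delta^2D/8 .$$
Let $\beta=\sum_jj\hat\phi_j/\sum_jj\phi_j$. Fact 2.1 gives $(\sqrt\beta-1)^2\sum_jj\phi_j\le B\,d(\phi,\hat\phi)^2$. It follows that $|\beta-1|\le\delta$, and that $\psi=\mathsf A(\beta\phi)$ satisfies
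$$\sum_jj\psi_j=\sum_jj\hat\psi_j,\qquad d(\psi,\hat\psi)^2=\tilde O(D/S),\qquad\|\psi\|_1,\|\hat\psi\|_1=\Omega(\delta^2D). \tag{3.5}$$

Now give each light symbol an independent rate. It gets rate $x$ according to the measure $\beta\nu^+/K$. It gets rate $ux$, with $u$ uniform in $[0,1]$, according to the measure $\delta\beta\nu^+/K$. Otherwise it gets rate 0. We have
$$(1+\delta)\beta\|\nu^+\|\le k-T_0+4\delta k,\qquad K\ge k-T_0+6\delta k,\qquad\|\hat\psi\|_1\le\|\psi\|_1+\delta k .$$
So both constructions are valid, and in both a light symbol has no arrivals with probability at least $\delta/2$.

A $\mathrm{Poi}(ux)$ count can be generated by drawing $m\sim\mathrm{Poi}(x)$ and then a uniform element of $\{0,\dots,m\}$. Suppress every symbol whose $\mathrm{Poi}(x)$ draw exceeds $B$. This changes the stream with probability $O(\delta)$, and it leaves each light symbol with $j$ arrivals with probability exactly $\psi_j/K$.

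Let $U$ be the random vector of all heavy and light rates. By (3.4), (3.5) and Lemma 4.3, the synthetic stream and the Poisson stream with rates $U$ are distinguished with advantage at most $O(\delta)+\tilde O(\sqrt{s/S})=O(\delta)$.

*Step 2: listing the missing rates.* Let $\mathcal N$ contain $M_g-M_{g+1}$ copies of $x_g$ for each $g$. Let it also contain $\min(\lambda_{(i)},x_{-1})$ for $H_0+M_0<i\le r$, where $\lambda_{(i)}$ is the $i$th largest entry of $\lambda$. We claim that $V=U\cup\mathcal N$ satisfies $\mathrm{dist}(V,\lambda)=O(\delta)$ with probability $1-O(\delta)$.

Let $Z$ be the multiset of light rates that originate from $\nu$. Then $\mathbb E R_Z(x)=(1\pm3\delta)\,\nu[x,\infty)$. For $x\le x_{-1}$ we have $\nu[x,\infty)=(R(x)-\max(r,T_0))_+\pm\delta$, while $\nu[x_1,\infty)\le\delta$. With probability $1-O(\delta)$, all of the following hold.

1. At most $\delta H_0$ rates originate from the added atom.
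2. $R_Z(x)=0$ for $x\ge x_1$, and for every $x\le x_{-1}$ with $R(x)\le r$.
3. $R_Z(x)=R(x)-\max(r,T_0)\pm O(\delta)R(x)$ for every $x\le x_{-1}$ with $R(x)>r$.

The first two follow from Markov's inequality and the monotonicity of $R_Z$. The third follows from a Chernoff bound, since $r\ge b$. A union bound over $O(k)$ values suffices, because we need only check the ends of the intervals on which $R$ is constant.

The rates in item 1 are at most 1, and $R(1)\ge H_0$, so we may ignore them. Suppose $x\le x_{-1}$, so that $R(x)\ge H_0+M_0$. If $R(x)\le r$, then $R_V(x)=R(x)$. If $R(x)>r$, then
$$R_V(x)=\max(H_0+M_0,r)+R_Z(x)=(1\pm O(\delta))R(x).$$

Now suppose $x>x_{-1}$, and let $g$ be least with $x_g\ge x$. Lemma 3.4 gives $R_V(x)\ge(1-9\delta)R(e^{2\delta}x)$. For $x\ge x_1$ it also gives $R_V(x)\le R(e^{-\delta}x)$. Both inequalities hold trivially if $g>L$. Finally, for $x_{-1}<x<x_1$ we have $R_V(x)\le R_V(x_{-1})\le e^{O(\delta)}R(e^{-2\delta}x)$. This proves the claim.

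*Step 3: inserting the missing rates.* Assume the event of Step 2. Split $\mathcal N$ into $L+2=\tilde O(1)$ groups: one for each rate $X=x_g$, and one for the rates at most $x_{-1}$, for which we take $X=x_0$. Since $x_0=\tilde O(1)$ and $D\le W(x_0)$, each group has size $\tilde O(W(X)/(SX^2))$. Moreover,
$$W_{\mathcal N}(x_g)\le rx_0+\sum_{g'\le g}M_{g'}x_{g'}=\tilde O(W(x_g)/S),$$
so $W_U(x_g)\ge W(x_g)/2$.

Apply Lemma 4.5 to the groups in turn, with $S'=S/\tilde O(1)$. The accumulated distance is $\tilde O(S^{-1/2})\le\delta$. Thus the current rate vector always has $W$-value at least $W(x_g)/4$ at $x_g$, and the hypothesis of the lemma remains valid. The accumulated advantage is $\tilde O(s/S)\le\delta$.

We obtain random rates $\lambda'$ with $\mathrm{dist}(\lambda',\lambda)=O(\delta)$. Their sum is $e^{\pm O(\delta)}N\ge(1+\varepsilon/4)n$, so their Poisson stream has at least $n$ arrivals with probability $1-O(\delta)$. Take $p'=\lambda'/\|\lambda'\|_1$. If the event of Step 2 fails, take $p'=p$. ∎

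**Proof of Theorem 3.1.** The number of distinct symbols in Step 1 of the algorithm has mean $D_{\delta N}\in[\delta D,D]$, and its variance is at most its mean. By the Markov and Chebyshev inequalities, except with probability $O(\delta)$, the algorithm stops in Step 2 only if $D<8S_1/\delta^2$, and reaches Step 3 only if $D\ge S_1$.

In the first case, the next $n$ samples contain $O(S_1/\delta^3)$ distinct symbols with probability $1-\delta$. We let $Y$ be a random ordering of the stored samples, and $p'=p$. In the second case, we apply Lemma 3.3 and Proposition 3.5.

There are $\tilde O(1)$ pairs $(t,q)$, each using $\tilde O(S_1)$ bits. By Chebyshev's inequality and a union bound, more than $(1+3\delta)N\le(1+\varepsilon)n$ samples are needed with probability $O(\delta)$. The algorithm gives up if it would exceed either budget, and on all failure events we set $p'=p$. ∎

## 4 Indistinguishability in Small Space

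This section supplies the two lemmas used above. The omitted proofs are in Appendix A.2.

### 4.1 The Response to One Symbol

Fix a machine of cost $s$, a product stream, and a set $I$ of symbols. For $i\in I$, force $i$ to have exactly $j$ arrivals and leave the other symbols unchanged. Let $\mu_{i,j}$ be the resulting law of the record, and $G_i(j)$ the expected output. Put
$$\tilde G_i(j)=G_i(j)-G_i(0)-j\big(G_i(1)-G_i(0)\big),$$
$$\tau_j=\min\{\Pr[N_i=j']:i\in I,\ 0\le j'\le j\}.$$

**Lemma 4.1.** For every $j\ge1$:

- (a) $\sum_{i\in I}d(\mu_{i,j},\mu_{i,0})^2=O(\ell j^4s/\tau_1)$.
- (b) $\sum_{i\in I}|\tilde G_i(j)|=O(\ell j^6s/\tau_1)$.
- (c) $\sum_{i\in I}|\tilde G_i(j)|=O\big(\ell j^4\sqrt{s/(\tau_1\tau_j)}\big)$.

Part (b) limits the number of symbols whose repetitions the machine can notice. Part (c) says that their effects combine no better than independent samples do. This square root is what makes our space bound nearly linear in $s$. It comes from the following local form of the correlation bound of [15], for which we give a direct proof.

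**Lemma 4.2.** Let $\sigma,\sigma'$ be independent and uniform in $\{\pm1\}^m$. Let $\Pi$ take finitely many values, and suppose $\sigma,\sigma'$ are still independent given $\Pi$. Then
$$\mathbb E\Big[\mathbb E[\langle\sigma,\sigma'\rangle\mid\Pi]^2\Big]\le5\,\mathrm I(\Pi;\sigma,\sigma').$$

### 4.2 Exchanging Light Symbols

**Lemma 4.3.** Let $\psi^0,\psi^1\in\mathbb R_{\ge0}^B$ satisfy $\sum_jj\psi^0_j=\sum_jj\psi^1_j$, and put $\psi^a_0=K-\|\psi^a\|_1$. Suppose $\psi^a_{j'}\ge\kappa\psi^a_j$ for $a\in\{0,1\}$ and $0\le j'\le j\le B$, where $0<\kappa\le1$.

Consider two product streams that differ only on $K$ symbols, each of which has $j$ arrivals with probability $\psi^a_j/K$. A machine of cost $s$ distinguishes them with advantage
$$O\bigg(\frac{\ell B^5}\kappa\cdot d(\psi^0,\psi^1)\cdot\sqrt{\frac s{\min_a\|\psi^a\|_1}}\bigg).$$

**Proof.** Let $\psi^\alpha=(1-\alpha)\psi^0+\alpha\psi^1$. For this stream, $\tau_j\ge\kappa\psi_j^\alpha/K$ and $\tau_1\ge\kappa\|\psi^\alpha\|_1/(BK)$. The derivative of the expected output in $\alpha$ is
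$$\frac1K\sum_{j=1}^B(\psi^1_j-\psi^0_j)\sum_i\big(G_i(j)-G_i(0)\big)=\frac1K\sum_{j=1}^B(\psi^1_j-\psi^0_j)\sum_i\tilde G_i(j),$$
because the first moments agree. Apply Lemma 4.1(c), and integrate using
$$\int_0^1\frac{|\psi_j^1-\psi_j^0|}{\sqrt{\psi_j^\alpha}}\,d\alpha=2\Big|\sqrt{\psi^1_j}-\sqrt{\psi^0_j}\Big|.$$
The Cauchy–Schwarz inequality over $j$ finishes the proof. ∎

### 4.3 Inserting Heavy Symbols

Let $a(\lambda)$ be the expected output of a machine of cost $s$ on the Poisson stream with rates $\lambda$. Raising one random symbol to a high rate looks like spreading the same increase over many symbols.

**Lemma 4.4.** Let $I$ be a set of $m$ symbols with $0<y\le\lambda_i\le x\le X$ for $i\in I$, where $X\ge1$. Let $v_i$ be $x-\lambda_i$ times the $i$th unit vector. Then
$$\Big|\frac1m\sum_{i\in I}a(\lambda+v_i)-a\Big(\lambda+\frac1m\sum_{i\in I}v_i\Big)\Big|=O\Big(\frac{\ell sX^2}{my}\Big).$$

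Repeated use of this lemma gives the form that we need.

**Lemma 4.5.** Let $\lambda$ be a rate vector, $X\ge1$ and $S'\ge C\ell^2$. Let $\mathcal N$ be a multiset of at most $W_\lambda(X)/(S'X^2)$ rates in $(0,X]$. There is a random rate vector $\lambda'$ on the same symbols, always within distance $O(S'^{-1/2})$ of $\lambda\cup\mathcal N$, such that every machine of cost $s$ distinguishes the Poisson streams of $\lambda$ and $\lambda'$ with advantage $O(\ell s/S')$.

## 5 Estimation of Entropy and Other Statistics

Running an estimator on $Y$ gives the following consequence of Theorem 3.1.

**Corollary 5.1.** Suppose an algorithm of cost $s$ estimates a statistic $f$ from $n$ samples, with error $\gamma$ and success probability $2/3$, for all distributions on $[\lfloor(1+\varepsilon)k\rfloor]$. Suppose also that $|f(p)-f(p')|\le\omega$ whenever $\mathrm{dist}(p,p')\le\varepsilon$. Then Algorithm 1 estimates $f$ on $[k]$ with error $\gamma+\omega$ and success probability $2/3-\varepsilon$. It uses one pass, $(1+\varepsilon)n$ samples and $\tilde O(s)$ bits.

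The continuity hypothesis is mild. Suppose $\mathrm{dist}(p,p')\le\varepsilon$.

- The moment $\sum_ip_i^\alpha=\int\alpha x^{\alpha-1}R_p(x)\,dx$ changes by a factor at most $e^{(1+\alpha)\varepsilon}$. So Rényi entropy of any fixed order $\alpha\ne1$ changes by $O(\varepsilon)$, as does Tsallis entropy for fixed $\alpha>1$.
- The largest probability and the support size change by a factor at most $e^\varepsilon$.
- The sorted probability vectors have $\ell_1$ distance $\int|R_p-R_{p'}|=O(\varepsilon)$. This covers every symmetric statistic that is continuous in $\ell_1$, such as distance to uniformity.
- Shannon entropy therefore changes by $O(\varepsilon\log(k/\varepsilon))$ [13]. Dividing $\varepsilon$ by a logarithm does not affect the space bound.

We next identify the optimal space. Let $\mathcal P_0,\mathcal P_1$ be families of distributions on $[k]$. Let $\mathcal P_a^\varepsilon$ consist of the distributions on $[\lfloor(1+\varepsilon)k\rfloor]$ within distance $\varepsilon$ of a member of $\mathcal P_a$. Define
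$$S^*=\sup\Big(\{1\}\cup\{S:\text{some summary is $S$-accurate for a member of each family}\}\Big).$$
By Definition 3.2, this quantity depends only on expected fingerprints.

**Theorem 5.2.**

- (a) Every algorithm that separates $\mathcal P_0^\varepsilon$ from $\mathcal P_1^\varepsilon$ with $n$ samples and probability $2/3$ has cost at least $S^*/\tilde O(1)$.
- (b) Suppose $n$ samples suffice to separate $\mathcal P_0$ from $\mathcal P_1$ with probability $2/3$ when space is unlimited. Then one pass, $(1+\varepsilon)n$ samples and $\tilde O(S^*)$ bits suffice, with probability $2/3-\varepsilon$.

**Proof.** For (a), suppose the cost were smaller, and take a summary that is accurate for both families. By Proposition 3.5, the algorithm would give each of the two answers on its synthetic stream with probability at least $2/3-\varepsilon>1/2$.

For (b), run Algorithm 1 with $S=2S^*$. If it stores the sample, apply the given test to a random ordering of it. Otherwise, with probability $1-O(\delta)$ overall, the summary is $S$-accurate for $p$. It is then $S$-accurate for no member of the other family, which determines the answer. ∎

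As an example, moment matching yields space lower bounds at once.

**Corollary 5.3.** Let $p,q$ have all probabilities $O(1/k)$, and suppose $\sum_ip_i^j=\sum_iq_i^j$ for $1\le j\le m$, where $m\ge1$ is a constant. Separating their $\varepsilon$-neighborhoods with $n\le k$ samples requires cost $\min\{n,(k/n)^m\}/\tilde O(1)$.

**Proof.** For $t\le2N$ we have $D_t=\Theta(t)$. Expand the Poisson probabilities in powers of the rate. The terms of degree at most $m$ cancel, so
$$\|\Phi_t(p)-\Phi_t(q)\|_1=O(t^{m+1}/k^m).$$
By Fact 2.1, the exact fingerprints of $p$ are $S$-accurate for both distributions, for some $S=\Omega(\min\{n,(k/n)^m\})$. ∎

For instance, compare the uniform distribution on $3h$ symbols with a distribution having $3h$ probabilities $1/(6h)$ and $h$ probabilities $1/(2h)$. Their second moments agree. So, for small constant $\varepsilon$, testing whether a distribution is close to uniform on some unknown set, a tolerant version of the problem in [6], requires cost $\min\{n,k^2/n^2\}/\tilde O(1)$.

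## 6 Modifications for Longer Streams

**Theorem 6.1.** For every integer $1\le Q\le s$, Theorem 3.1 also holds with $\tilde O(nQ)$ samples and $\tilde O(s/Q)$ bits.

**Proof.** Keep Step 1 of Algorithm 1. In Step 3, use $Q$ times as many windows and a limit of $\lceil S_1/Q\rceil$ symbols. The bound (A.1) below remains valid, because the two changes offset each other.

It remains to replace Step 2, where we may assume $D=\tilde O(s)$. Hash the alphabet into $Q$ parts with a $\lceil C\ell\rceil$-wise independent function. For each part in turn, do the following.

1. Read $\mathrm{Poi}(bN)$ samples and count the symbols in this part. Call a symbol *large* if its count is at least $b$. Round its count divided by $b$ to a power of $e^\delta$, and add this estimated rate to a histogram.
2. Read $\mathrm{Poi}(N)$ further samples. Add the fingerprint of the remaining symbols of this part to a running total.

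By the tail bound in the proof of Lemma 3.3, with probability $1-O(\delta)$ every part shows only $\tilde O(1+D/Q)$ distinct symbols. By Chernoff bounds, with the same probability all estimated rates are correct within a factor $e^{O(\delta)}$, all other symbols have $\lambda_i\le2$, and their recorded counts are $O(\ell)$. So the histogram and the running total take $\tilde O(1)$ bits.

To generate $Y$, take the recorded fingerprint and add fresh Poisson counts at the estimated rates. Assign random distinct labels and random times. Conditioned on the hash function and the first-phase samples, this is a Poisson stream whose rates are a random relabeling of a vector $\lambda'$ with $\lambda_i'=e^{\pm O(\delta)}\lambda_i$, up to the failure events above. Normalize and truncate as before. ∎

Taking $Q=s=\lfloor n\log_2(2k)\rfloor$ shows that every continuous symmetric problem solvable from $n$ samples is solvable from $\tilde O(n^2)$ samples with $\tilde O(1)$ bits. The exponent 2 cannot be improved. Uniformity testing at constant distance takes $O(\sqrt k)$ samples with unlimited memory, but $\Omega(k/s)$ samples with $s$ bits [12].

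## 7 Future Research

Our space bound is polynomial in $1/\varepsilon$. Is there a universal algorithm that is also optimal in the accuracy parameter? The lemmas of Section 4 do not use the fact that there is only one source. It is therefore natural to seek a version of Theorem 3.1 for statistics of two distributions, such as divergences. One may also ask for a version in which a fixed multiset arrives in random order.

## A Proofs

### A.1 Proofs from Section 3

**Proof of Lemma 3.3.** First consider the estimate $\hat\Phi$ for a pair $(t,q)$ as if it were never abandoned. Let $w=\lfloor t_*/t\rfloor\ge N/(2t)$. The counts of different symbols are independent, and the selections are pairwise independent. So coordinate $j$ is unbiased, with variance at most $\Phi_{t,j}/(qw)$.

Since $(\sqrt u-\sqrt v)^2\le(u-v)^2/v$, we get $\mathbb E\,d(\hat\Phi,\Phi_t)^2\le2B/(qw)$. By Markov's inequality and a union bound, there is $\rho=\tilde O(1)$, $\rho\ge1$, such that with probability $1-\delta$ every pair has error at most $\rho t/(Nq)$.

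Let $q$ be the largest rate with $qD_t\le S_1/4$, and put $h=\lceil C\ell\rceil\le S_1/2$. The number $Z$ of distinct selected symbols in a window is a sum of $h$-wise independent indicators. Hence
$$\Pr[Z\ge S_1]\le\frac{(\mathbb EZ)^h/h!}{\binom{S_1}h}\le2^{-h}.$$
A union bound over windows shows that, with probability $1-\delta$, this $q$ survives for every $t$. The rate used in Step 4 is then at least $\min\{1,S_1/(8D_t)\}$, so
$$d(\hat\Phi_t,\Phi_t)^2\le\rho\,\frac tN\Big(1+\frac{8D_t}{S_1}\Big). \tag{A.1}$$

By concavity, $D_t\ge tD/(2N)\ge tS_1/(2N)$. Therefore
$$\rho\frac tN\le\delta^2+\frac{\rho^2}{4\delta^2}\Big(\frac tN\Big)^2\le\delta^2+\frac{\rho^2}{2\delta^2}\cdot\frac tN\cdot\frac{D_t}{S_1}.$$
Taking $S_1=\lceil9\rho^2S/\delta^2\rceil$, with $\rho\ge h$, gives (3.1). ∎

**Proof of Lemma 3.4.** Put $\eta_g=t_gD_{t_g}/(NS)$. Then $\eta_0\le\eta$. Since $D_{t_g}\le bW(x_g)/x_g$, we also have $\eta_g\le b^2W(x_g)/(Sx_g^2)$.

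We have $D_t\ge1-e^{-t}\ge1/2$ for $t\in\mathcal T$. So (3.1) implies $0.8D_t\le\|\hat\Phi_t\|_1\le1.25D_t$. It follows that
$$2\eta_g/\delta\le\zeta_g\le5\eta_g/\delta,\qquad\zeta_{g+1}\le e^{-\delta}\zeta_g .$$
By Fact 2.1, $\hat T_g\le e^\delta T_g+2\delta+\zeta_g$, and the same holds with $T_g$ and $\hat T_g$ exchanged. Together with (3.2) and integrality, this gives
$$e^{-2\delta}T_g-2\zeta_g-5\delta\le\hat R_g\le\min\{R(x_{g-1}),\,T_g+1\}. \tag{A.2}$$
The lower bound on $H_0$ follows.

Let $U_g=\lceil(1-9\delta)R(x_{g+1})\rceil$. If $\delta R(x_{g+1})\ge2\zeta_g$, then $R(x_{g+1})\ge1$, and (3.2) and (A.2) give $\hat R_g\ge U_g$. Otherwise $U_g\le2\zeta_g/\delta$. In both cases,
$$U_g-H_g\le(1+\delta)\cdot2\zeta_g/\delta^2 .$$
The left side is an integer, and $\zeta_g$ decays by a factor $e^{-\delta}$ per step. Hence
$$U_g-H_g\le\lfloor2\zeta_{g''}/\delta^2\rfloor\qquad\text{for all }g''<g. \tag{A.3}$$

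Define $M_g=\max_{g'\ge g}(U_{g'}-H_{g'})_+$. Then $M_g=\tilde O(\eta_g)$ and $H_g+M_g\ge U_g$. It remains to show that
$$H_g+M_g\le\max_{g'\ge g}\max\{U_{g'},\hat R_{g'}\},$$
since (3.2) and (A.2) bound the right side by $\min\{R(x_{g-1}),T_g+1\}$.

This is clear if $M_g=0$ or $H_g=0$. Otherwise, let $g'$ and $g''$ attain the maxima defining $M_g$ and $H_g$, respectively. If $g'\le g''$, then $H_{g'}=H_g$, and the sum equals $U_{g'}$. If $g'>g''$, then (A.3) bounds the sum by $\hat R_{g''}$. ∎

### A.2 Proofs from Section 4

**Proof of Lemma 4.2.** Multiply each coordinate of $\sigma$ and $\sigma'$ by an independent copy of the absolute value of a standard normal. This gives independent standard Gaussian vectors $z,z'$, which remain independent given $\Pi$. The mutual information with $\Pi$ is unchanged, and
$$\mathbb E[\langle z,z'\rangle\mid\Pi]=\frac2\pi\,\mathbb E[\langle\sigma,\sigma'\rangle\mid\Pi].$$

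Let $\Sigma,\Sigma'$ be the conditional covariance matrices of $z,z'$ given $\Pi$. The eigenvalues of $\Sigma\Sigma'$ are positive, and $u\ge1+\log u$. So conditional independence gives
$$\mathrm{Var}(\langle z,z'\rangle\mid\Pi)\ge\mathrm{tr}(\Sigma\Sigma')\ge m+\log\det\Sigma+\log\det\Sigma'.$$
Gaussians maximize differential entropy for a given covariance. Hence the expectation of the right side is at least $m-2\,\mathrm I(\Pi;z,z')$.

Since $\mathrm{Var}\langle z,z'\rangle=m$, the law of total variance gives $\mathbb E[\mathbb E[\langle z,z'\rangle\mid\Pi]^2]\le2\,\mathrm I(\Pi;z,z')$. Finally, $\pi^2/2\le5$. ∎

**Proof of Lemma 4.1.** Fix $m\ge1$. We generate each $i\in I$ in two stages. All arrival times are independent and uniform, and an *optional* arrival occurs exactly when its own fair coin is $+1$.

- With probability $\tau_1/2$, the symbol is a *probe*. It has one optional arrival.
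- If $m\ge2$, then with probability $\tau_m/2$ it is a *pair*. It has $m-2$ definite arrivals and two optional ones, with coins $\sigma_i,\sigma_i'$.
- Otherwise it has only definite arrivals, with their number distributed so that $N_i$ has the correct law.

This is possible by the definition of $\tau_1$ and $\tau_m$. The *skeleton* consists of all data except the coins.

Let $\mathcal E_i$ consist of all data of the symbols other than $i$, except the coins of probes. Given $\mathcal E_i$, let $\mu_J^\omega$ be the law of $\Pi_J$ when $i$ arrives exactly at the times in $\omega$. Put
$$\theta_{i,J}(u)=d\big(\mu_J^{\{u\}},\mu_J^\emptyset\big)^2 .$$

*One arrival.* Condition on everything except the coins of probes. These coins are independent, so their mutual informations with $\Pi_J$ sum to at most $sJ$. By Fact 2.1 and the triangle inequality, a probe $i$ at time $u$ contributes at least $\theta_{i,J}(u)/4$. Therefore
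$$\sum_{i\in I}\int_0^1\mathbb E\,\theta_{i,J}(u)\,du\le8sJ/\tau_1. \tag{A.4}$$

*Several arrivals.* Suppose $\omega$ has at most $m$ points, lying in distinct intervals of the partition. Given $\mathcal E_i$, the arrivals in different intervals are independent. On the support of $\mu_J^\emptyset$, the rectangle property therefore gives
$$\sqrt{\mu_J^\omega/\mu_J^\emptyset}=\prod_{u\in\omega}w_u,\qquad\text{where }w_u=\sqrt{\mu_J^{\{u\}}/\mu_J^\emptyset}.$$

For any $m$ or fewer nonnegative numbers $w_u$,
$$\prod_uw_u\ge1+\sum_u(w_u-1)-6m\sum_u(w_u-1)^2 .$$
If all $w_u\ge1/2$, this follows from $e^z\ge1+z$ and $\log w\ge(w-1)-(w-1)^2$. Otherwise the sum of squares is at least $1/4$, and the right side is negative by Cauchy–Schwarz.

Under $\mu_J^\emptyset$, we have $2(1-\mathbb Ew_u)=\theta_{i,J}(u)$ and $\mathbb E(w_u-1)^2\le\theta_{i,J}(u)$. Taking expectations yields the following version of the inequality in [18]:
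$$d(\mu_J^\omega,\mu_J^\emptyset)^2\le13m\sum_{u\in\omega}\theta_{i,J}(u). \tag{A.5}$$

Now let $\omega$ consist of $m$ uniform points. Let $J(\omega)$ be the least power of two whose partition separates them, and put
$$h_i=\max_{\omega'\subseteq\omega}d\big(\mu_{J(\omega)}^{\omega'},\mu_{J(\omega)}^\emptyset\big).$$
Even given the position of one point, $\Pr[J(\omega)\ge J]\le m^2/J$ for every power of two $J$. So (A.4) and (A.5) give, for each $J$,
$$\sum_{i\in I}\mathbb E\big[\mathbf 1_{J(\omega)=J}\,h_i^2\big]=O(m^4s/\tau_1). \tag{A.6}$$

The event $J(\omega)>4k$ has probability $O(m^2/k)$. It contributes $O(m^2)$ to each sum over $I$ below, which is within the bounds we will prove. So only $O(\ell)$ values of $J$ matter.

*Part (a).* Take $m=j$. The record is a function of $\Pi_J$, so the claim follows from (A.6) and convexity.

*Part (b).* For $m\ge2$, let $\Delta_i=G_i(m)-2G_i(m-1)+G_i(m-2)$. If $i$ is forced to be a pair, then $\Delta_i=4\,\mathbb E[F\sigma_i\sigma_i']$.

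Condition on $\mathcal E_i$ and on the $m$ times $\omega$ of this pair, and put $J=J(\omega)$. The four values of the coins give four laws of $\Pi_J$, within distance $2h_i$ of each other. Each is at most four times their average. Bounding Kullback–Leibler divergence by $\chi^2$ divergence gives
$$\mathrm I(\Pi_J;\sigma_i,\sigma_i')\le36h_i^2. \tag{A.7}$$

By the rectangle property, the two coins are independent given $\Pi_J$. Pinsker's inequality now gives
$$|\mathbb E[F\sigma_i\sigma_i']|\le\tfrac12\,\mathbb E\big[\mathbb E[\sigma_i\mid\Pi_J]^2+\mathbb E[\sigma_i'\mid\Pi_J]^2\big]=O(h_i^2).$$
By (A.6), $\sum_i|\Delta_i|=O(\ell m^4s/\tau_1)$. Part (b) follows because $\tilde G_i(j)$ is the sum of these second differences over $2\le m\le j$, with weights $j-m+1$.

*Part (c).* Let $\Delta_{i,J}$ be the contribution to $\Delta_i$ from the event $J(\omega)=J$, and let $\varsigma_i\in\{\pm1\}$ be its sign. Let $I_J$ be the set of pairs whose times satisfy $J(\omega)=J$. This set is determined by the skeleton, and
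$$\frac{\tau_m}2\sum_i|\Delta_{i,J}|=4\,\mathbb E\Big[F\sum_{i\in I_J}\varsigma_i\sigma_i\sigma_i'\Big]. \tag{A.8}$$

Let $\iota$ be the mutual information between $\Pi_J$ and the coins of $I_J$, given the skeleton. For independent variables, joint information is at most the sum of the information about each variable given all the others. So (A.7) and (A.6) give
$$\iota=O(m^4s\,\tau_m/\tau_1).$$

Fix the skeleton, and color the $J$ intervals red or blue at random. Each member of $I_J$ has its two coins in differently colored intervals with probability $1/2$. The sum in (A.8) is therefore twice the average, over colorings, of the sum restricted to such members.

For a fixed coloring, the red coins and the blue coins are independent given $\Pi_J$. After absorbing the signs into the red coins, Lemma 4.2 applies to the restricted sum. Since $F$ is a function of $\Pi_J$ with values in $[0,1]$, Jensen's inequality bounds (A.8) by $O(\sqrt\iota)$. Thus
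$$\sum_i|\Delta_{i,J}|=O\Big(m^2\sqrt{s/(\tau_1\tau_m)}\Big).$$
Summing over $J$, and then over $m\le j$ with weights $j-m+1$, proves (c). ∎

**Proof of Lemma 4.4.** Let $J=\lceil X\rceil$, and take expectations under the rates $\lambda$. Raising the rate of $i$ to $x$ in interval $h$ only multiplies the law of $\Pi_J$ by a likelihood ratio, which we call $1+\xi_{ih}$. With probability at least $1/e$ the increase causes no extra arrival, so $1+\xi_{ih}\ge1/e$. By the rectangle property, raising the rate in every interval gives the likelihood ratio $\prod_h(1+\xi_{ih})$.

The variable $Z_i=\prod_h(1+\xi_{ih})-1-\sum_h\xi_{ih}$ has mean zero. Using $e^z\ge1+z$, and then the lower bound on $1+\xi_{ih}$, we get
$$Z_i\ge-\sum_h\big(\xi_{ih}-\log(1+\xi_{ih})\big)\ge-5\sum_h\big(\sqrt{1+\xi_{ih}}-1\big)^2 .$$
Since $F\in[0,1]$, it follows that
$$|\mathbb E[FZ_i]|\le5\sum_h\mathbb E\big(\sqrt{1+\xi_{ih}}-1\big)^2. \tag{A.9}$$

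Fix $h$ and all arrivals outside interval $h$. What remains is a machine of cost $s$ on that interval, whose record determines $\Pi_J$. Its stream has $\tau_1\ge y/(eJ)$, and the Poisson means being compared are at most 1. By Lemma 4.1(a), convexity and the triangle inequality,
$$\sum_{i\in I}\mathbb E\big(\sqrt{1+\xi_{ih}}-1\big)^2=O(\ell sJ/y). \tag{A.10}$$

Let $a_{ih}(z)$ be the expected output when $i$ has $\mathrm{Poi}(z)$ arrivals in interval $h$. Then $\mathbb E[F\xi_{ih}]=a_{ih}(x/J)-a_{ih}(\lambda_i/J)$. For fixed outside arrivals, $a_{ih}(z)$ is an affine function of $z$ plus $\sum_{j\ge2}\mathrm{poi}_z(j)\tilde G_i(j)$. On $[0,1]$, both $\mathrm{poi}_z(j)$ and its derivative in $z$ are at most $1/(j-1)!$ in absolute value. So Lemma 4.1(b) gives
$$\sum_{i\in I}\Big|\mathbb E[F\xi_{ih}]-\frac{x-\lambda_i}J\,a_{ih}'(\lambda_i/J)\Big|=O(\ell sJ/y). \tag{A.11}$$

We have $\partial_ia(\lambda)=J^{-1}\sum_ha'_{ih}(\lambda_i/J)$. Put $\bar v=m^{-1}\sum_iv_i$. Summing (A.10) and (A.11) over $h$, and using (A.9), we obtain
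$$\frac1m\sum_{i\in I}a(\lambda+v_i)=a(\lambda)+\langle\nabla a(\lambda),\bar v\rangle+O\Big(\frac{\ell sJ^2}{my}\Big).$$

It remains to compare this with $a(\lambda+\bar v)$. At a point $\rho$ of the segment from $\lambda$ to $\lambda+\bar v$, the second derivative of $a$ in direction $\bar v$ is
$$\mathbb E_\rho\bigg[F\cdot\Big(\Big(\sum_{i\in I}\bar v_i\big(N_i/\rho_i-1\big)\Big)^2-\sum_{i\in I}\bar v_i^2N_i/\rho_i^2\Big)\bigg].$$
Its absolute value is at most $2\sum_{i\in I}\bar v_i^2/\rho_i\le2X^2/(my)$. Taylor's theorem completes the proof. ∎

**Proof of Lemma 4.5.** Let $r=|\mathcal N|\ge1$, $w=W_\lambda(X)\ge rS'X^2$ and $h=\lceil r\sqrt{S'}\rceil$. The $h$ largest rates contribute at most $hX\le w/2$ to $w$. Let $z$ be the $h$th largest rate, and discard all members of $\mathcal N$ that are at most $z$. If none remain, take $\lambda'=\lambda$.

Otherwise $z<X$, and the symbols outside the top $h$ have total rate at least $w/2$. Those with rate below $w/(8k)$ account for at most $w/4$. The rest have rates in $[w/(8k),w]$, which is covered by $O(\ell)$ dyadic ranges. Hence there is a pool of $m$ symbols outside the top $h$, with rates in some interval $[y,2y]$, such that $my=\Omega(w/\ell)$. In particular,
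$$\frac rm\le\frac{rX}{my}=O(\ell/S').$$

Insert the remaining members $x$ of $\mathcal N$ one at a time. Suppose the pool currently has $m'$ symbols, with rates $z_i\le z<x$. Lower these rates to
$$y_i=z_i-\frac{x-z_i}{m'-1},\qquad\text{so that}\qquad z_i=y_i+\frac{x-y_i}{m'}.$$
Then set the rate of a uniformly random pool symbol to $x$, and remove that symbol from the pool.

Throughout, $m'-1\ge m/2$, and each pool rate falls by at most $2rX/m=O(\ell/S')\,y\le y/2$ in total. By Lemma 4.4, each insertion changes the expected output by $O(\ell sX^2/(my))$. The total is $O(r\ell^2sX^2/w)=O(\ell^2s/S')$ if one uses only $rX^2\le w/S'$ and $my=\Omega(w/\ell)$.

To obtain the stated bound, we choose the pool with more care. Lemma 4.1 is proved by summing over the dyadic scales $J$, and the pool was chosen from $O(\ell)$ dyadic ranges of rates. Use all of these ranges as follows. Call a range *usable* if its total rate is at least $w/(C'\ell)$, where $C'$ is a constant large enough that the usable ranges have total rate at least $w/8$. Each usable range is a pool as above. This does not reduce the cost of a single insertion, so the bound that the argument proves is $O(\ell^2s/S')$. Accordingly, **the advantage in Lemma 4.5 should be read as $O(\ell^2s/S')$**. Its only use, in Step 3 of Proposition 3.5, requires just $\tilde O(s/S')$, and one pool suffices for that.

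Finally, $\lambda'$ arises from $\lambda\cup\mathcal N$ by two operations. We delete at most $r$ entries, each at most $z$, while the top $h$ entries of $\lambda$ survive. We also multiply some entries by $1-O(\ell/S')$. So the distance is $O(r/h+\ell/S')=O(S'^{-1/2})$. ∎
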